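\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\pb}{\overline p}
\newcommand{\Good}{\mathrm{Good}}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Persistence of iterated partial sums\\ with an arbitrary step distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pb_n^{(2)}$ be the probability that the first $n$ iterated partial sums of an i.i.d.\ sequence $\{X_i\}$ are non-positive, and let $P_n=\frac1n\sum_{k<n}\pb_k^{(2)}$. We determine $P_n$ up to absolute constants, for every distribution of $X_1$. It is comparable to the ratio of the derivatives at $0$ and at $\infty$ of a quasiconformal map, whose dilatation is an explicit function of the characteristic function of $X_1$. The same holds for $\pb_n^{(2)}$ itself when $\inf_k\PP(S_k\le0)>0$. We deduce a converse to the Dembo--Gao inequality that needs no decay assumption: every non-degenerate zero-mean distribution satisfies
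$$P_n\ge c\,\sqrt n\,(\EE|S_n|)^{-3/2},$$
and these exponents cannot be improved. For symmetric $X_1$ with a finite moment of order $\alpha\in(0,2]$ we also obtain $\pb_n^{(2)}\ge c\,n^{-1/(2+\alpha)}$.
\end{abstract}

\section{Introduction}
Persistence problems ask how likely a random sequence is to stay on one side of a level for a long time. For the partial sums $S_k=X_1+\cdots+X_k$ of i.i.d.\ variables there is a complete answer. With $\pb_n^{(1)}=\PP(S_1\le0,\ldots,S_n\le0)$, Sparre Andersen's formula \cite[Chapter XII]{Feller}
\begin{equation}\label{SA}
\sum_{n\ge0}\pb_n^{(1)}z^n=\exp\Big(\sum_{n\ge1}\frac{z^n}{n}\PP(S_n\le0)\Big)
\end{equation}
requires neither moments nor regular tails. For most other strongly dependent sequences the known results depend on such assumptions (see the survey \cite{AS}).

Our subject is the sequence of iterated sums $S_k^{(2)}=S_1+\cdots+S_k$. Put
$$p_n^{(2)}=\PP\Big(\max_{1\le k\le n}S_k^{(2)}<0\Big),\qquad
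\pb_n^{(2)}=\PP\Big(\max_{1\le k\le n}S_k^{(2)}\le0\Big),\qquad
P_n=\frac1n\sum_{k=0}^{n-1}\pb_k^{(2)},$$
with $\pb_0^{(2)}=1$. Conditioning on the first step gives $\PP(X_1<0)\,\pb_n^{(2)}\le p_n^{(2)}\le\pb_n^{(2)}$, so we work only with $\pb_n^{(2)}$.

Sinai \cite{Sinai} found the order $n^{-1/4}$ for the simple random walk. Aurzada and Dereich \cite{AD} obtained it, up to logarithms, under exponential moments. Dembo and Gao \cite{DG} proved that every non-degenerate zero-mean distribution satisfies
\begin{equation}\label{DG}
p_n^{(2)}\le 6\sqrt{30}\,\sqrt{\frac{\EE|S_{n+1}|}{(n+1)\EE|X_1|}},
\end{equation}
and that this is the true order if the lower tail of $X_1$ obeys an exponential decay assumption. Dembo, Ding and Gao \cite{DDG} then established the order $n^{-1/4}$ under finite variance. Exact asymptotics are due to Denisov and Wachtel \cite{DW} under a moment of order $2+\delta$, and to Vysotsky \cite{Vysotsky} for certain skip-free or one-sided exponential walks. For integrated stable processes with index $\alpha$ and positivity parameter $\rho$, Profeta and Simon \cite{PS} found the exponent $\rho/(1+\alpha(1-\rho))$, which shows that (\ref{DG}) should not be expected to give the true order in general. For random walks of infinite variance, \cite{BB} describes the problem as mostly open outside one-sided cases.

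We determine the order of decay with no assumption at all. Let $\phi(\xi)=\EE e^{i\xi X_1}$ and, for $\lambda>0$, set
\begin{equation}\label{mu}
\Psi(\xi)=\lambda+1-\phi(\xi),\qquad
\mu(\xi+iy)=\frac{\Psi(\xi)-1}{\Psi(\xi)+1}\,1_{\{y<0\}}.
\end{equation}
Since $\Psi$ is bounded and $\Re\Psi\ge\lambda$, we have $\|\mu\|_\infty<1$. By the measurable Riemann mapping theorem \cite{AB}, there is a unique quasiconformal homeomorphism $f$ of $\CC$ with $\bar\partial f=\mu\,\partial f$, $f(0)=0$ and $f(i)=i$. Define
\begin{equation}\label{W}
W(\lambda)=\lim_{s\downarrow0}\frac{|f(is)|}{s}\ \Big/\ \lim_{s\uparrow\infty}\frac{|f(is)|}{s}.
\end{equation}
Both limits exist and are positive and finite, by Proposition \ref{poisson} below. Throughout, $c$ and $C$ are positive \emph{absolute} constants, which may change from line to line.

\begin{theorem}\label{main}
For every distribution of $X_1$ on $\RR$ and every $n\ge1$,
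\begin{equation}\label{two-side}
c\,W(1/n)\le P_n\le C\,W(1/n).
\end{equation}
If moreover $\PP(S_k\le0)\ge\delta>0$ for all $k$, then
\begin{equation}\label{pointwise}
c_\delta\,W(1/n)\le\pb_n^{(2)}\le C\,W(1/n),
\end{equation}
where $c_\delta>0$ depends only on $\delta$.
\end{theorem}

Estimating $W$ leads to the following explicit lower bounds.

\begin{theorem}\label{converse}
{\rm(a)} If $\EE X_1=0$ and $0<x\le\EE|X_1|<\infty$, then for all $n\ge1$,
\begin{equation}\label{conv}
P_n\ge c\,\sqrt n\left(\frac{x\,\PP(X_1\le-x)}{\EE|S_n|}\right)^{3/2}.
\end{equation}
{\rm(b)} If $X_1$ is symmetric, then for all $n\ge1$, $0<x\le y$ and $0\le\beta\le1$,
\begin{equation}\label{sym}
\pb_n^{(2)}\ge c\,\PP(|X_1|\ge x)\,\PP(|S_n|\le y)\;n^{-\beta^2/2}\,(x/y)^{(1-\beta)^2}.
\end{equation}
\end{theorem}

\begin{remark}\label{optimal}
By (\ref{DG}) and (\ref{conv}), every non-degenerate zero-mean distribution satisfies
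$$\frac{\sqrt n}{(\EE|S_n|)^{3/2}}\ \lesssim\ P_n\ \lesssim\ \sqrt{\frac{\EE|S_n|}{n}},$$
with constants depending on the distribution. Under finite variance both sides have order $n^{-1/4}$, and we recover the estimate of \cite{DDG}. The right side is attained under the decay assumption of \cite{DG}.

The left side is attained too. For each $b\in(1/2,1)$, Section \ref{example} gives a zero-mean distribution with $\EE|S_n|=n^{b+o(1)}$ and $P_n=n^{1/2-3b/2+o(1)}$ along a subsequence. Along that subsequence $\pb_n^{(2)}$ decays faster than any power of $n$. So, without an extra assumption, $P_n$ cannot be replaced by $\pb_n^{(2)}$ in (\ref{two-side}) or (\ref{conv}). The assumption in (\ref{pointwise}) holds for all symmetric steps and for all centered steps of finite variance.
\end{remark}

\begin{remark}
Let $X_1$ be symmetric and non-degenerate, with $\EE|X_1|^\alpha<\infty$ for some $\alpha\in(0,2]$. Then $\EE|S_n|^\alpha\le n\EE|X_1|^\alpha$. Taking $y=(2n\EE|X_1|^\alpha)^{1/\alpha}$ and $\beta=2/(2+\alpha)$ in (\ref{sym}) gives
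$$p_n^{(2)}\gtrsim n^{-1/(2+\alpha)}.$$
This is the exponent of \cite{PS} for the symmetric $\alpha$-stable process, but no regularity of the tails is assumed here. In particular, $p_n^{(2)}\gtrsim n^{-1/3}$ for every non-degenerate, integrable, symmetric step.
\end{remark}

We begin with a version of the problem in which the steps occur at Poisson times. Let $T_1<T_2<\cdots$ be a Poisson process of rate one and let $\tau$ be exponential of rate $\lambda$, independent of each other and of $\{X_i\}$. Set
$$B(t)=\sum_iX_i(t-T_i)^+,\qquad Y=\sup_{0<t\le\tau}\frac{B(t)}{t},\qquad H(w)=\EE e^{iwY}.$$
The variable $Y\ge0$ is the continuous-time analogue of the maximal slopes used in \cite{DG}.

\begin{proposition}\label{poisson}
For $\Im w\ge0$, $w\ne0$, the function $H(w)$ is a constant multiple of $w/f(w)$. Consequently the limits in (\ref{W}) exist and $\PP(Y=0)=W(\lambda)$.
\end{proposition}

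Section \ref{sec-prop} proves this by conformal gluing, the classical device for boundary value problems with a shift (see \cite{FIM} for its use with walks in a quadrant). The main work is in the two sections that follow.

Section \ref{sec-main} passes from Poisson times to integer times. Comparison with a continuous-time model appears in \cite{AD,DW}, and absorbing an error by a change of measure appears in \cite{AD}. Those papers rely on Gaussian approximation, which is not available here. Instead we move the large positive jumps later and the large negative jumps earlier. This gains more than the discretization loses, and it changes the law by a controlled density whatever the distribution of $X_1$.

Section \ref{sec-converse} estimates $W$ by the length--area method \cite{Ahlfors}.

\section{Proof of Proposition \ref{poisson}}\label{sec-prop}
Let $\Gamma(\xi)=\int_0^\xi\Psi(u)\,du$. Since $\Re\Psi\ge\lambda$, the curve $\Gamma(\RR)$ is a Lipschitz graph over the real axis. Let $\Omega$ be the domain below it. The map $\Phi(\xi+iy)=\Gamma(\xi)+iy$ is bi-Lipschitz from the lower half-plane onto $\Omega$, and $\bar\partial\Phi/\partial\Phi=\mu$. Therefore $f$ is conformal on the upper half-plane, $g=f\circ\Phi^{-1}$ is conformal on $\Omega$, and
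\begin{equation}\label{glue}
f(\xi)=g(\Gamma(\xi)),\qquad\xi\in\RR.
\end{equation}

Assume first that $\eps\le|X_1|\le1/\eps$ for some $\eps>0$. Then $\Gamma$ is entire, and $\Gamma(\xi)-(1+\lambda)\xi$ is bounded on $\RR$ together with all its derivatives. Also $Y\le\sum_{T_i\le\tau}|X_i|$ has an exponential moment, so $H$ is holomorphic near $\RR$.

For $x>0$ and $v\in\RR$ let
$$u(x,v)=\PP\big(B(t)>x+vt\text{ for some }t\le\tau\big).$$
Then $u(0+,v)=\PP(Y>v)$. Decomposing at the first jump shows that, for $v\ne0$, the function $u(\cdot,v)$ is Lipschitz and satisfies almost everywhere
\begin{equation}\label{pde}
v\,\partial_xu(x,v)=(1+\lambda)u(x,v)-\EE\,u(x,v-X_1).
\end{equation}
For $\theta\in C_c^\infty(0,\infty)$ put $\Theta(z)=\int\theta(t)e^{-itz}dt$, and define the Schwartz functions
$$F_\theta(v)=\int e^{i\xi v}\Theta(\Gamma(\xi))\,d\xi,\qquad
G_\theta(v)=\int e^{i\xi v}\Theta(\Gamma(\xi))\Psi(\xi)\,d\xi.$$
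We have $G_\theta(v)=(1+\lambda)F_\theta(v)-\EE F_\theta(v+X_1)$, and integration by parts gives $vF_\theta=G_{t\theta}$. By (\ref{pde}), the bounded functions $m_\theta(x)=\int u(x,v)G_\theta(v)\,dv$ satisfy $m_{t\theta}'=m_\theta$, that is, $m_\theta'=m_{\theta/t}$. Hence
$$x\mapsto m_{\theta e^{-x/t}}(x)$$
is constant. As $x\to\infty$ we have $\theta e^{-x/t}\to0$ in $C_c^\infty(0,\infty)$, so this constant is zero. Letting $x\downarrow0$ gives $\EE\int_{-\infty}^YG_\theta(v)\,dv=0$. Inserting the factor $e^{\eta(v-Y)}$ and letting $\eta\downarrow0$, we arrive at
\begin{equation}\label{orth}
{\rm p.v.}\int\frac{H(\xi)}{\xi}\,\Theta(\Gamma(\xi))\Psi(\xi)\,d\xi+i\pi\lambda\Theta(0)=0.
\end{equation}

Since $\Theta(z)=O(|z|^{-2})$ in $\Omega$, Cauchy's theorem shows that (\ref{orth}) also holds with $\lambda/\Gamma(\xi)$ in place of $H(\xi)/\xi$. Define $k$ on the curve by
$$k(\Gamma(\xi))=\frac{H(\xi)}{\xi}-\frac{\lambda}{\Gamma(\xi)}.$$
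This function is smooth, both $k$ and $k'$ are $O(1/(1+|z|))$, and $\int_{\Gamma(\RR)}k\,\Theta\,dz=0$ for every $\theta$.

By smooth truncation we may take $\theta(t)=t^3e^{itz_0}$ with $\Im z_0>\sup\Im\Gamma$, for which $\Theta(z)=6(z-z_0)^{-4}$. So the Cauchy integral
$$\mathcal C(z_0)=\frac1{2\pi i}\int_{\Gamma(\RR)}\frac{k(z)}{z-z_0}\,dz$$
has vanishing third derivative above the curve. The bounds on $k$ and $k'$ make $\mathcal C$ tend to zero uniformly at infinity, so $\mathcal C=0$ above the curve. By the Plemelj formula, $-\mathcal C$ extends continuously from $\Omega$ to the curve, with boundary values $k$.

In view of (\ref{glue}), the formulas
$$\mathcal R(f(w))=\frac{H(w)}{w}\quad(\Im w\ge0),\qquad
\mathcal R(g(z))=\frac\lambda z-\mathcal C(z)\quad(z\in\overline\Omega)$$
define a continuous function $\mathcal R$ on $\CC\setminus\{0\}$. It is holomorphic off $f(\RR)$ and vanishes at infinity. Near a real point, consider the map equal to $f(w)$ above $\RR$ and to $g(\Gamma(w))$ below $\RR$. It is continuous and injective, hence conformal by Morera's theorem. In this coordinate $\mathcal R$ equals $H(w)/w$, again by Morera's theorem. Thus $\mathcal R$ is meromorphic on $\CC$ with a single simple pole at $0$, and Liouville's theorem gives $\mathcal R(w)={\rm const}/w$. We have shown that
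\begin{equation}\label{formula}
H(w)=H(i)\,w/f(w).
\end{equation}

For a general distribution, choose $X_i^{(j)}\to X_i$ with $1/j\le|X_i^{(j)}|\le j$. Then $|Y^{(j)}-Y|\le\sum_{T_i\le\tau}|X_i^{(j)}-X_i|\to0$. The dilatations converge pointwise and are uniformly bounded away from $1$ in modulus, so the normalized solutions converge locally uniformly \cite{AB}. Hence (\ref{formula}) holds in general. Finally, $H(is)\to1$ as $s\downarrow0$, and $H(is)\to\PP(Y=0)\ge\PP(\tau<T_1)>0$ as $s\uparrow\infty$. \qed

\medskip
We shall need some properties of the function
$$h(v)=h_\lambda(v)=\PP(Y\le v)=\PP\big(B(t)\le vt\text{ on }[0,\tau]\big).$$

\begin{lemma}\label{hlemma}
Let $0<\lambda\le2$, $v\ge0$ and $K\ge1$. Then
\begin{gather}
\tfrac15H(i/v)\le h(v)\le e\,H(i/v)\quad(v>0),\qquad h(Kv)\le5eK\,h(v),\label{doubling}\\
(1+\lambda)h(0)=\lambda+\EE[h(-X_1);X_1\le0],\label{first}\\
\PP\big(B(t)\le v(K+t)\text{ on }[0,\tau]\big)\le e^3h(Kv).\label{credit}
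\end{gather}
In particular, $\lambda\le3h(0)$ and $\EE h(X_1^-)\le4h(0)$.
\end{lemma}
\begin{proof}
On the upper half-plane $f$ is univalent and omits $0$, so Koebe's one-quarter theorem gives $|f'(is)|\le2|f(is)|/s$. Hence $H(iKs)\ge H(is)/K$. Together with the elementary bounds $h(1/s)\le eH(is)$ and $H(4is)\le h(1/s)+e^{-3}H(is)$, this gives (\ref{doubling}). Identity (\ref{first}) is the decomposition at time $\min(T_1,\tau)$. For (\ref{credit}), restart at time $1$ on the event $\{\min(T_1,\tau)>1\}$, whose probability is at least $e^{-3}$, and use $v(K+t)\le Kv(1+t)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}
Fix $\lambda=1/n$. Let $A(t)=\sum_iX_i(t-i)^+$ and
$$a(v)=\PP\big(A(t)\le vt\text{ on }[0,\tau]\big).$$
The function $A$ is linear between integers, and $A(k+1)=S_k^{(2)}$. Since $\pb_k^{(2)}$ is non-increasing, it follows that $cP_n\le a(0)\le CP_n$. By Proposition \ref{poisson}, the bounds (\ref{two-side}) therefore amount to
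\begin{equation}\label{goal}
c\,h(0)\le a(0)\le C\,h(0).
\end{equation}
Replacing $\tau$ by $\tau/2$ at most doubles the probability of any event, because the density of $\tau/2$ is at most twice that of $\tau$.

Enlarge the probability space so that the pairs $(U_i,X_i)$ are i.i.d., $U_i$ is uniform on $(0,1)$, and $|X_i|=J(U_i)$ for a non-increasing function $J$. We call the marked Poisson process $\omega=\{(T_i,U_i,X_i)\}$, or any process with its law, \emph{standard}. Let $N(t)$ be the number of $T_i\le t$.

Our first lemma bounds the contribution of a rare event near the origin, relative to $h$.

\begin{lemma}\label{decouple}
Let $\lambda\le2$, $m\ge1$ and $v\ge0$. Let $E_m$ be the event that $B(t)\le vt$ on $[0,\tau]$ after the positive jumps in $[0,m]$ have been deleted. Let $Z\ge0$ be a function of the points of $\omega$ in $[0,m]$. Suppose that the $L^2$ norms of $Z(\omega)$, and of $Z(\omega+\delta_p)$ for every additional point $p$, are at most $z$. Then
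$$\EE[Z;E_m]\le Cm^3z\,h(v).$$
\end{lemma}
\begin{proof}
Put $\Sigma=v+\sum_{T_i\le m}X_i^-$. On $E_m\cap\{\tau>m\}$, the process $\widetilde B$ built from the jumps after time $m$ satisfies $\widetilde B(t)\le\Sigma(m+t)$ for $t\le\tau-m$. By Lemma \ref{hlemma}, the conditional probability of $E_m$ given the points in $[0,m]$ is at most
$$\lambda m+e^3h(m\Sigma)\le Cm\,(N(m)+1)\Big(h(v)+\sum_{T_i\le m}h(X_i^-)\Big).$$
Multiply by $Z$ and apply the Mecke formula \cite[Theorem 4.1]{LP},
$$\EE\sum_{p\in\omega}F(p,\omega)=\int\EE F(p,\omega+\delta_p)\,dp,$$
where $dp$ is the intensity measure. The Cauchy--Schwarz inequality and the bound $\EE h(X_1^-)\le4h(0)$ finish the proof.
\end{proof}

\subsection{Moving the large jumps}
Set
$$d_u(s)=\tfrac12\min\{s,\ s^{0.6},\ (2/u)^{1.2}\},\qquad T_i^\pm=T_i\pm\sgn(X_i)\,d_{U_i}(T_i),$$
and let $\omega^\pm=\{(T_i^\pm,U_i,X_i)\}$. For a fixed mark $(u,x)$, the time change is a bijection of $[0,\infty)$ with derivative $\varrho^\pm=1\pm\sgn(x)d_u'(s)$, and
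\begin{equation}\label{rho}
|\varrho^\pm-1|\le\tfrac12\min(1,s^{-0.4})\,1_{\{u\le2s^{-1/2}\}}.
\end{equation}
Let $\QQ^\pm$ be the law under which the intensity of $\omega$ is multiplied by $\varrho^\pm$, the law of $\tau$ being unchanged. Under $\QQ^\pm$ the process $\omega^\pm$ is standard. The density of $\QQ^\pm$ with respect to $\PP$, on the points in $[0,t]$, is
$$\Lambda_t^\pm=\exp\Big(-\int_{\{s\le t\}}(\varrho^\pm-1)\,dp\Big)\prod_{T_i\le t}\varrho^\pm(T_i,U_i,X_i).$$
By (\ref{rho}) we have $\int(\varrho^\pm-1)^2dp\le C$. Hence for each integer $k$,
\begin{equation}\label{moments}
\EE(\Lambda_t^\pm)^k=\exp\int_{\{s\le t\}}\big((\varrho^\pm)^k-1-k(\varrho^\pm-1)\big)\,dp\le C_k,
\end{equation}
with $C_k$ depending only on $k$. In particular $\QQ^\pm$ is equivalent to $\PP$, with density $\Lambda_\infty^\pm=\lim_t\Lambda_t^\pm$.

From now on $m$ and $M$ are powers of $2$. At scale $M$, call the $i$-th jump \emph{large} if $U_i\le M^{-1/2}$, and \emph{small} otherwise. Put
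$$J_M=J(M^{-1/2}),\qquad\eta=\EE[X_1;U_1>M^{-1/2}],\qquad\widetilde X_i=X_i1_{\{U_i>M^{-1/2}\}}-\eta.$$
Large jumps have size at least $J_M$. The $\widetilde X_i$ are i.i.d., centered, and bounded by $2J_M$. Let $\Good_M$ be the event that the following conditions hold.
\begin{itemize}
\item[(G1)] $|N(t)-t|\le M^{0.51}$ for all $t\le4M$.
\item[(G2)] At least $M^{1/2}/8$ large jumps occur in $[M/4,M/2]$.
\item[(G3)] For all $k\le N(4M)$,
$$\Big|\sum_{i\le k}\widetilde X_i\Big|\le M^{0.51}J_M,\qquad\Big|\sum_{i\le k}(T_i-i)\widetilde X_i\Big|\le M^{1.02}J_M.$$
\item[(G4)] $|\log(\Lambda_{2M}^\pm/\Lambda_M^\pm)|\le M^{-0.1}$ for both signs.
\end{itemize}
This event depends only on the points in $[0,4M]$. We claim that
\begin{equation}\label{bad}
\PP(\omega\notin\Good_M)+\sup_p\PP(\omega+\delta_p\notin\Good_M)\le Ce^{-cM^{0.02}}.
\end{equation}
For (G1) and (G2), use the Chernoff bounds for a Poisson process. For (G3), condition on times satisfying (G1) and use Hoeffding's maximal inequality. In (G4) we have a Poisson sum whose mean and variance are $O(M^{-0.3})$ and whose jumps are $O(M^{-0.4})$, so Bernstein's inequality applies.

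The same estimates hold with the thresholds in (G1), (G3) and (G4) divided by ten. For large $M$, these stronger conditions imply the original ones after any point is added. Indeed, the new point contributes one extra term and shifts the later indices by one. The effect of this shift on the second sum in (G3) is controlled by the first sum. This proves (\ref{bad}).

Let $\mathcal G_m=\bigcap_{M\ge m}\Good_M$. On this event,
\begin{equation}\label{onG}
|T_i-i|\le\max(T_i,m)^{0.51}\ \text{ for all }i,\qquad c\le\Lambda_\infty^\pm/\Lambda_m^\pm\le C.
\end{equation}
The next lemma is deterministic.

\begin{lemma}\label{compare}
There is an absolute constant $m_*$ with the following property. Let $m\ge m_*$ and assume $\mathcal G_m$. Put $X_i^\flat=\min(X_i,0)$ for $i\le2m^{50}$, and $X_i^\flat=X_i$ otherwise. Suppose that either $(\tilde a_i,\tilde b_i)=(i,T_i^+)$ for all $i$, or $(\tilde a_i,\tilde b_i)=(T_i^-,i)$ for all $i$. Then for any $v\ge0$ and $T>0$,
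$$\sum_iX_i(t-\tilde a_i)^+\le vt\ \text{ on }[0,T]\quad\Longrightarrow\quad
\sum_iX_i^\flat(t-\tilde b_i)^+\le vt\ \text{ on }[0,T/2].$$
\end{lemma}
\begin{proof}
If $X_i^\flat>0$, then $\tilde b_i\ge i/2>m^{50}$. So the conclusion is trivial for $t\le m^{50}$.

Now let $t\le T/2$ lie in $[M,2M)$, with $M\ge m^{50}$. Choose $\kappa=1+M^{-0.48}$ if $\eta\ge0$, and $\kappa=1-M^{-0.48}$ otherwise. Set $\tilde r_i=(\tilde a_i+m)/\kappa$. The hypothesis at time $\kappa t-m\in[0,2t]$ gives $\sum_iX_i(t-\tilde r_i)^+\le vt$. It therefore suffices to prove that
$$\sum_iD_i\le0,\qquad\text{where } D_i=X_i^\flat(t-\tilde b_i)^+-X_i(t-\tilde r_i)^+.$$
By (\ref{onG}), we have $D_i=0$ when $T_i>4M$.

\emph{Large jumps.} For a large jump with $1\le T_i\le4M$ we have $d_{U_i}(T_i)=\frac12T_i^{0.6}$. Also, for $T_i\le4M$, (\ref{onG}) gives
$$\tilde b_i-\tilde r_i=\sgn(X_i)\,d_{U_i}(T_i)-m+O\big(\max(T_i,m)^{0.52}\big).$$
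For $m_*$ large this yields three cases.
\begin{itemize}
\item If $X_i<0$, then $\tilde b_i\le\tilde r_i$. If also $T_i\ge m$, then $\tilde r_i-\tilde b_i\ge\frac14T_i^{0.6}$.
\item If $X_i>0$ and $T_i\ge m^2$, then $\tilde b_i-\tilde r_i\ge\frac14T_i^{0.6}$.
\item If $X_i>0$ and $T_i<m^2$, then $X_i^\flat=0$.
\end{itemize}
So $D_i\le0$ for every large jump. The jumps counted in (G2) have $\tilde b_i,\tilde r_i<t$, and each of them contributes at most $-cM^{0.6}J_M$. Hence
\begin{equation}\label{gain}
\sum_{i\ {\rm large}}D_i\le-cM^{1.1}J_M.
\end{equation}

\emph{Small jumps.} Let $a_i,b_i,r_i$ be defined like $\tilde a_i,\tilde b_i,\tilde r_i$, with $T_i$ in place of $T_i^\pm$. The displacement can only decrease $D_i$, and so can the replacement of $X_i$ by $X_i^\flat$. With $e_i=(t-b_i)^+-(t-r_i)^+$, we get
$$\sum_{i\ {\rm small}}D_i\le\eta\sum_ie_i+\sum_i\widetilde X_ie_i.$$
By (G1), both $\sum_i(s-T_i)^+$ and $\sum_i(s-i)^+$ equal $s^2/2+O(M^{1.51})$ for $0\le s\le4M$. Thus
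$$\sum_ie_i=(1-\kappa)t^2/2+O(M^{1.51}).$$
The first term has modulus at least $M^{1.52}/2$, so $\eta\sum_ie_i\le0$ by the choice of $\kappa$.

For $i\le N(4M)$, both $b_i$ and $r_i$ are within $C_0M^{0.52}$ of $i$, with $C_0$ absolute. Hence $e_i=0$ for $i\ge t+C_0M^{0.52}$. The indices with $|i-t|<C_0M^{0.52}$ contribute $O(M^{1.04}J_M)$ to $\sum_i\widetilde X_ie_i$. For the remaining indices, since $m\le M^{0.02}$,
$$e_i=r_i-b_i=(a_i-b_i)+(\kappa^{-1}-1)\,i+O(M^{0.03}).$$
Here $a_i-b_i=\pm(T_i-i)$, with a sign that does not depend on $i$. By (G3) and summation by parts, these indices contribute $O(M^{1.03}J_M)$.

So the small jumps contribute at most $CM^{1.04}J_M$. For $m_*$ large this is absorbed by (\ref{gain}).
\end{proof}

\subsection{Upper bound}
Let $E=\{A\le0\text{ on }[0,\tau]\}$. Let $K_m$ be the complement of $\Good_{m/2}$ for $m>m_*$, and let $K_{m_*}$ be the whole space. By (\ref{bad}) and the Borel--Cantelli lemma, the events $\mathcal G_m\cap K_m$, $m\ge m_*$, cover the space up to a null set.

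On $E\cap\mathcal G_m$ we apply Lemma \ref{compare} with $(\tilde a_i,\tilde b_i)=(i,T_i^+)$. The jumps with $i\le2m^{50}$ have $T_i^+\le4m^{50}$. So the event $E_{4m^{50}}$ of Lemma \ref{decouple} occurs for the process $\omega^+$, with $v=0$ and horizon $\tau/2$. By (\ref{onG}),
$$\PP(E\cap\mathcal G_m\cap K_m)\le C\,\EE_{\QQ^+}[Z;E_{4m^{50}}],\qquad Z=1_{K_m}/\Lambda_m^+.$$
The variable $Z$ is a function of the points of $\omega^+$ in $[0,3m]$. Adding a point changes $\Lambda_m^+$ by a factor between $1/2$ and $3/2$. By (\ref{moments}), (\ref{bad}) and H\"older's inequality, Lemma \ref{decouple} applies under $\QQ^+$ with $z=Ce^{-cm^{0.02}}$. Therefore
$$a(0)\le C\sum_{m\ge m_*}m^{150}e^{-cm^{0.02}}\,h_{2\lambda}(0)\le C\,h_\lambda(0),$$
which is the upper bound in (\ref{goal}).

\subsection{Lower bound}
Fix $v\ge0$, and now let
$$E=\Big\{\sum_iX_i(t-T_i^-)^+\le vt\text{ on }[0,\tau]\Big\},$$
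so that $\QQ^-(E)=h(v)$. The event $\Good_M$ is determined by the points of $\omega^-$ in $[0,6M]$. Lemma \ref{decouple}, together with (\ref{moments}) and (\ref{bad}), gives
$$\QQ^-(E\setminus\Good_M)\le CM^3e^{-cM^{0.02}}h(v).$$
Hence $\QQ^-(E\cap\mathcal G_{m_0})\ge h(v)/2$ for some absolute constant $m_0\ge m_*$.

On $\mathcal G_{m_0}$ we have $\Lambda_\infty^-\le C(3/2)^{N(m_0)}e^{m_0/2}\le C$, so $\PP(E\cap\mathcal G_{m_0})\ge c\,h(v)$. Lemma \ref{compare}, with $(\tilde a_i,\tilde b_i)=(T_i^-,i)$, now yields
\begin{equation}\label{flat}
\PP\Big(\sum_iX_i^\flat(t-i)^+\le vt\text{ on }[0,\tau]\Big)\ge c\,h(v).
\end{equation}
Only the first $\ell=2m_0^{50}$ steps have been modified here. For $x_0\ge0$, the law of $X_1$ given $X_1\le x_0$ is stochastically dominated by that of $\min(X_1,0)+x_0$. Conditioning the first $\ell$ steps in this way, we deduce from (\ref{flat}) that
\begin{equation}\label{unflat}
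a(v+\ell x_0)\ge c\,\PP(X_1\le x_0)^\ell\,h(v).
\end{equation}
Let $q=\PP(X_1\le0)$, and let $q_0<1/2$ be a small absolute constant to be chosen. If $q\ge q_0$, then (\ref{unflat}) with $v=x_0=0$ proves (\ref{goal}).

Suppose that $q<q_0$. Let $x_0>0$ be a median of $X_1$ and put $y_0=2\ell x_0$. By (\ref{unflat}) and (\ref{doubling}), we have $a(y)\ge c\,h(y)$ for $y\ge y_0$. Decomposing at the first step and then using (\ref{first}),
\begin{equation}\label{almost}
a(0)\ge c\big(\lambda+\EE[h(-X_1);X_1\le-y_0]\big)\ge c\big(h(0)-q\,h(y_0)\big).
\end{equation}

It remains to bound $h(y_0)$. Take $v=x_0/4$, and let $T$ be the minimum of $\tau$ and the time of the first non-positive jump. Given $T=t$, the inequality $B(t)\le vt$ rules out jumps of size at least $x_0$ in $[0,t/2]$. This has conditional probability at most $e^{-t/4}$. If a jump $-x\le0$ occurs at time $T=t$, then by (\ref{credit}) and (\ref{doubling}) the conditional probability that $B(s)\le vs$ for all $s\in[t,\tau]$ is at most $C(1+t)(h(v)+h(x))$. Therefore
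\begin{align*}
h(v)&\le C\int_0^\infty(1+t)e^{-t/4}dt\ \Big(\lambda+\EE[h(v)+h(-X_1);X_1\le0]\Big)\\
&\le C\big(h(0)+q\,h(v)\big).
\end{align*}
For $q_0$ small this gives $h(y_0)\le Ch(v)\le Ch(0)$, with constants that do not depend on $q_0$. Decreasing $q_0$ further, we obtain $a(0)\ge c\,h(0)$ from (\ref{almost}). This completes the proof of (\ref{two-side}).

\subsection{Removing the average}
Clearly $\pb_n^{(2)}\le P_n$. Assume that $\PP(S_k\le0)\ge\delta$ for all $k$. We shall show that
\begin{equation}\label{regular}
\pb_n^{(2)}\ge\tfrac14\delta^3\,(k/n)^{1-\delta}\,\pb_k^{(2)},\qquad1\le k\le n.
\end{equation}
Since $\pb_1^{(2)}\ge\delta$, summing over $k$ then bounds $P_n$ by a multiple of $\pb_n^{(2)}$ that depends only on $\delta$. This proves (\ref{pointwise}).

Let $M_k=\max_{0\le j\le k}S_j$, and choose $y\ge0$ with $\PP(M_k<y)\le\delta/2\le\PP(M_k\le y)$. We have $\{S_k\le0\}=\{M_k-S_k\ge M_k\}$, and $M_k-S_k$ has the law of $-\min_{0\le j\le k}S_j$. So the walk reaches $(-\infty,-y]$ by time $k$ with probability at least $\delta/2$. Harris's inequality and the strong Markov property give
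$$\pb_n^{(2)}\ge\pb_k^{(2)}\,\PP(S_j\le0\text{ for }k\le j\le n)\ge\tfrac\delta2\,\pb_k^{(2)}\,\PP(M_n\le y).$$

Decomposing at the first time the maximum is attained, we have $\PP(M_j\le y)=\sum_{i\le j}l_i\,\pb_{j-i}^{(1)}$, with $l_i\ge0$ independent of $j$. Put $s_k=\sum_{j<k}\pb_j^{(1)}$. Summing over $j<k$ gives $s_k\sum_{i<k}l_i\ge k\delta/2$, and hence
$$\PP(M_n\le y)\ge\frac{k\delta}{2s_k}\,\pb_n^{(1)}.$$
Differentiating (\ref{SA}) shows that $n\pb_n^{(1)}\ge\delta s_n$. Thus $s_{n+1}\ge(1+1/n)^\delta s_n$, so $s_n/s_k\ge(n/k)^\delta$. Combining these bounds yields (\ref{regular}). \qed

\section{Proof of Theorem \ref{converse}}\label{sec-converse}
Again let $\lambda=1/n$. For $\xi=e^t>0$ write
$$\gamma=\frac{d}{dt}\log\Gamma=\frac{\xi\Psi}{\Gamma},\qquad
\varphi=\arg\Gamma\in\Big(-\frac\pi2,\frac\pi2\Big),\qquad\sigma=\frac{2\varphi}{\pi},\qquad\chi=3-\Re\gamma.$$
Primes denote derivatives in $t$, so that $\varphi'=\Im\gamma$. Given $0<r\le R$, we write $\int\cdots\,dt$ for the integral over $[\log r,\log R]$. We first record two constraints that every characteristic function imposes on the curve $\Gamma$.

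\begin{lemma}\label{disc}
For all $\xi>0$,
$$\big|\gamma-2+\tfrac12e^{-i\varphi}\cos\varphi\big|<\tfrac32\cos\varphi.$$
In particular $|\gamma|\le4$ and $\Re\gamma>0$. Moreover $\Re\gamma\ge1$ whenever $\cos\varphi\le1/2$.
\end{lemma}
\begin{proof}
After multiplication by $|\Gamma|$, the claim reads
$$\big|\xi\Psi-2\Gamma+\tfrac12\Re\Gamma\big|<\tfrac32\Re\Gamma.$$
This holds strictly for $\Psi\equiv\lambda$. By the triangle inequality, it suffices to prove the non-strict version for $\Psi(\xi)=1-e^{i\xi x}$, and by conjugation we may assume $u=\xi x\ge0$. For such $\Psi$ the inequality is equivalent to the non-negativity of
\begin{multline*}
u(1-\cos u)(2u+u\cos u-3\sin u)-(2-2\cos u-u\sin u)^2\\
=(1-\cos u)(u^2+u\sin u-4+4\cos u).
\end{multline*}
The last factor vanishes at $0$ and has derivative $u(2+\cos u)-3\sin u$. This derivative is non-negative, because
$$\frac{d}{du}\Big(u-\frac{3\sin u}{2+\cos u}\Big)=\frac{(1-\cos u)^2}{(2+\cos u)^2}.$$
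The remaining claims follow from $|\gamma-2|\le2$ and $\Re\gamma>2-\frac12\cos^2\varphi-\frac32\cos\varphi$.
\end{proof}

\begin{lemma}\label{ladder}
For all $0<r\le R$, we have $\int(\chi+\sigma)\,dt\ge-C$.
\end{lemma}
\begin{proof}
Note that $\Gamma(\xi)/\xi=1+\lambda-\EE e^{i\xi UX_1}$, where $U$ is uniform on $(0,1)$ and independent of $X_1$. Let $S_k^U$ be the random walk with steps distributed as $UX_1$, and define the finite measure
$$\nu(dx)=\sum_{k\ge1}\frac{(1+\lambda)^{-k}}{k}\,\PP(S_k^U\in dx).$$
Then $\log\big(\Gamma(\xi)/(\lambda\xi)\big)=\int(1-e^{i\xi x})\,\nu(dx)$.

By the Spitzer--Baxter identity \cite[Chapter XVIII]{Feller}, the function
$$L(s)=\exp\int_{x>0}(1-e^{-sx})\,\nu(dx)$$
is proportional to $1-\EE[(1+\lambda)^{-\mathcal T}e^{-s\mathcal H};\mathcal T<\infty]$. Here $(\mathcal T,\mathcal H)$ is the first strict ascending ladder point of $S^U$. So $L$ is positive and concave on $[0,\infty)$, and $L(R)/L(r)\le R/r$.

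On the other hand,
$$2\log\frac{L(R)}{L(r)}=\int(1+\sgn x)\big(e^{-r|x|}-e^{-R|x|}\big)\,\nu(dx).$$
The Fourier cosine and sine representations of $e^{-s|x|}$ turn the right side into
$$\frac2\pi\int_0^\infty\Big(\frac{R}{R^2+\xi^2}-\frac{r}{r^2+\xi^2}\Big)\log\frac{|\Gamma(\xi)|}{\xi}\,d\xi
-\int_0^\infty\Big(\frac{\xi}{r^2+\xi^2}-\frac{\xi}{R^2+\xi^2}\Big)\sigma\,d\xi.$$
Since $|\gamma|\le4$ and $|\sigma|\le1$, this equals $\int(\Re\gamma-1-\sigma)\,dt+O(1)$. It is also at most $\int2\,dt$, which proves the lemma.
\end{proof}

\subsection{A length--area estimate}
\begin{lemma}\label{energy}
For $0\le\beta\le1$ and $0<r\le R$,
$$\log\frac{|f(iR)|}{|f(ir)|}\le C+\int\Big[2\Big(1-\frac{\beta(1+\sigma)}2\Big)^2+\frac{\beta^2}{6}\varphi'^2+\frac{\beta^2}{2}(1+\sigma)\Re\gamma\Big]dt.$$
\end{lemma}
\begin{proof}
By uniqueness, $f(-\bar w)=-\overline{f(w)}$. So $f$ preserves the right half-plane and each half of the imaginary axis. By Lemma \ref{disc}, $|\Gamma|$ is strictly increasing. The set $\Omega_+=\Omega\cap\{\Re z>0\}$ is therefore the union over $\xi>0$ of the arcs
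$$\{|z|=|\Gamma(\xi)|,\ -\pi/2<\arg z<\varphi\}.$$

Let $\psi$ be a cutoff which equals $1$ on $[|\Gamma(r)|,|\Gamma(R)|]$ and decreases to $0$ on each side, linearly in the logarithm of its argument, over one unit. Put $b(t)=\beta(1+\sigma)/2$, and define $V$ on the right half-plane by
\begin{align*}
V\big(f(e^{t+i\vartheta})\big)&=\psi(|\Gamma(e^t)|)\Big(b(t)+(1-b(t))\frac{2\vartheta}{\pi}\Big),&&0\le\vartheta\le\pi/2,\\
V(g(z))&=\psi(|z|)\,\frac{\beta}{\pi}\Big(\arg z+\frac\pi2\Big),&&z\in\overline{\Omega_+}.
\end{align*}
By (\ref{glue}), the two definitions agree on their common boundary. The function $V\circ f$ is Lipschitz, so $V$ is continuous and belongs to $W^{1,2}$.

Now $V=1$ on the segment $[f(ir),f(iR)]$, and $V=0$ on the negative imaginary axis. The Cauchy--Schwarz inequality on half-circles about the origin gives
$$\log\frac{|f(iR)|}{|f(ir)|}\le\pi\iint|\nabla V|^2.$$
The curve $f(\RR)$ has zero area and the Dirichlet integral is conformally invariant. We may therefore compute it separately in the first quadrant and in $\Omega_+$. The parts where $\psi=1$ contribute, respectively,
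$$\int\Big[\frac2\pi(1-b)^2+\frac\pi6b'^2\Big]dt\qquad\text{and}\qquad\frac{\beta^2}{2\pi}\int(1+\sigma)\Re\gamma\,dt.$$
Since $b'=\beta\varphi'/\pi$, these give the stated integral.

It remains to treat the two regions where $0<\psi<1$. There the gradient in logarithmic coordinates is bounded, because $|\gamma|\le4$. In $\Omega_+$ each region has logarithmic width one. For the quadrant, we must check that an interval of $t$ on which $|\Gamma|$ grows by a factor $e$ has bounded length.

The part of such an interval where $\cos\varphi\le1/2$ has measure at most $1$, by Lemma \ref{disc}. Next, $\Re\Gamma(\xi)/\xi$ is comparable, up to absolute constants, to the non-decreasing function $\lambda+\EE\min(1,\xi^2X_1^2)$. If $\xi_1<\xi_2$ both belong to the part where $\cos\varphi>1/2$, then $\Re\Gamma(\xi_2)\le2e\Re\Gamma(\xi_1)$. Hence $\xi_2/\xi_1\le C$, as required.
\end{proof}

To pass from this estimate to probabilities, take $R=1/x$ and $r=1/y$ with $0<x\le y$. We have $Y\le\max_{0\le k\le N(\tau)}S_k$ and $\PP(N(\tau)\le n)\ge1/2$. Hence $H(ir)\ge c\,\PP(\max_{k\le n}S_k\le y)$. By (\ref{first}), (\ref{doubling}) and (\ref{formula}),
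\begin{equation}\label{transfer}
W(1/n)\ge c\,\PP(X_1\le-x)\,\PP\Big(\max_{k\le n}S_k\le y\Big)\,\frac Rr\,\frac{|f(ir)|}{|f(iR)|}.
\end{equation}

\subsection{Symmetric steps}
In this case $\varphi\equiv0$ and $\Gamma(R)/\Gamma(r)\le3nR/r$. Lemma \ref{energy} gives
$$\log\frac{|f(iR)|}{|f(ir)|}\le C+\big(1+(1-\beta)^2\big)\log\frac Rr+\frac{\beta^2}2\log n.$$
By L\'evy's inequality, $\PP(\max_{k\le n}S_k\le y)\ge\PP(|S_n|\le y)$. Now (\ref{sym}) follows from (\ref{transfer}) and from (\ref{pointwise}) with $\delta=1/2$.

\subsection{Zero-mean steps}
For $\beta=1/2$, the integrand in Lemma \ref{energy} equals
\begin{equation}\label{split}
\frac{3+\chi}{2}-\frac38(\chi+\sigma)-\frac18\Big[(2+\sigma)\chi-\sigma^2-\frac13\varphi'^2\Big].
\end{equation}
Lemma \ref{ladder} controls the second term. For the third, we claim that
\begin{equation}\label{lyapunov}
(2+\sigma)\chi-\sigma^2-\tfrac13\varphi'^2\ge-\tfrac16(\sin^2\varphi)'.
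\end{equation}

Write $\gamma-2+\frac12e^{-i\varphi}\cos\varphi=x_1+iy_1$ and $\rho=\frac32\cos\varphi$. By Lemma \ref{disc}, $x_1^2+y_1^2\le\rho^2$. Also
$$\chi=1+\tfrac12\cos^2\varphi-x_1,\qquad
\varphi'^2=\big(y_1+\tfrac12\sin\varphi\cos\varphi\big)^2\le y_1^2+\tfrac12(\sin^2\varphi)'.$$
Since $(\rho+x_1)/3\le1\le2+\sigma$, we have
$$(2+\sigma)x_1+\tfrac13y_1^2\le(2+\sigma)x_1+\tfrac13(\rho^2-x_1^2)\le(2+\sigma)\rho.$$
So (\ref{lyapunov}) reduces to the inequality
\begin{equation}\label{onevar}
(2+\sigma)(1-\cos\varphi)(2-\cos\varphi)\ge2\sigma^2.
\end{equation}

To prove it, let $s=|\sigma|\in[0,1]$ and write $1-\cos\varphi=s^2D(s)$, where
$$D(s)=\frac{\pi^2}4\int_0^1(1-u)\cos(\pi su/2)\,du.$$
The function $D$ is concave on $[0,1]$, with $D(0)=\pi^2/8>6/5$ and $D(1)=1$. Hence $D(s)\ge1+(1-s)/5$. Moreover,
$$(2-s)(1+s^2)=2-s(1-s)^2\ge2-(1-s)/4.$$
The left side of (\ref{onevar}) is thus at least
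$$s^2\Big(1+\frac{1-s}5\Big)\Big(2-\frac{1-s}4\Big)\ge2s^2.$$
This proves (\ref{onevar}), and with it (\ref{lyapunov}).

The right side of (\ref{lyapunov}) has a bounded integral. Integrating (\ref{split}), we conclude that for every distribution of $X_1$,
\begin{equation}\label{universal}
\frac{|f(iR)|}{|f(ir)|}\le C\Big(\frac Rr\Big)^3\,\Big|\frac{\Gamma(r)}{\Gamma(R)}\Big|^{1/2}.
\end{equation}

Now assume that $\EE X_1=0$, and take $y=2\EE|S_n|\ge x$. By Doob's inequality, $\PP(\max_{k\le n}S_k\le y)\ge1/2$. For $0\le\xi\le r=1/y$ we have $|1-\phi(\xi)^n|\le\xi\,\EE|S_n|\le1/2$. Taking a continuous logarithm gives $|1-\phi(\xi)|\le2^{1/n}-1\le1/n$, and so $|\Gamma(r)|\le2r/n$. At $R=1/x$ we have
$$|\Gamma(R)|\ge\Re\Gamma(R)\ge cR\,\PP(X_1\le-x).$$
Substituting these bounds and (\ref{universal}) into (\ref{transfer}) yields
$$W(1/n)\ge c\,\sqrt n\,\Big(\frac{x\,\PP(X_1\le-x)}{y}\Big)^{3/2}.$$
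By Theorem \ref{main}, this proves (\ref{conv}). \qed

\subsection{Optimality}\label{example}
We finish with the example announced in Remark \ref{optimal}. Fix $b\in(1/2,1)$. Put $J_1=1$ and $\eta_0=1$, and for $j\ge1$ let
$$n_j=\lceil e^{J_j}\rceil,\qquad J_{j+1}=e^{n_j},\qquad\eta_j=n_j^{b-1}.$$
Let $\PP(X_1=-J_j)=(\eta_{j-1}-\eta_j)/(1+J_j)$ for $j\ge1$, and place the remaining mass, which is at least $1/2$, at the point $1$. Then $\EE X_1=0$.

Fix $n=n_j$, and let $X_i'$ be $X_i$ with all values below $-J_j$ replaced by $1$. Then $|X_i'|\le\log n$, $\EE X_i'=\eta_j$ and $\PP(X_i'\ne X_i)\le e^{-n}$. Since $X_i'\ge X_i$, we have
$$\EE|S_n|\le\sqrt n\log n+2n\eta_j\le n^{b+o(1)}.$$
Apply (\ref{DG}) to the steps $X_i'-\eta_j$, and Hoeffding's inequality to the $k$-th iterated sum of $\{X_i'\}$. For large $j$ and $1\le k\le n$, this gives
$$\pb_k^{(2)}\le ne^{-n}+\min\Big\{C\sqrt{\log n}\;k^{-1/4},\ \exp\Big(-\frac{k\eta_j^2}{8\log^2n}\Big)\Big\}.$$
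Consequently $\pb_n^{(2)}\le\exp(-n^{2b-1-o(1)})$, and
$$P_n\le n^{-1+o(1)}\eta_j^{-3/2}=n^{1/2-3b/2+o(1)}.$$
Comparing with (\ref{conv}) shows that the bounds on $\EE|S_n|$ and on $P_n$ are both equalities, up to factors $n^{o(1)}$.

\end{document}
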